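# Willmore spheres in every codimension: a closed form and the energy spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Ma, Wang and Wang that every Willmore two-sphere in $S^n$ has energy $4\pi d$ with $d$ an integer. Following Anand's monad formula for unitons, we express the sphere in closed form through a skew matrix pencil of size $4d$. We deduce that it lies in a sphere of dimension at most $2d$, and we determine all energies of full Willmore spheres in $S^n$ for every $n\ge4$. As an application, the Willmore flow of a sphere with energy below $8\pi$ converges to a round sphere in every codimension.

## 1. Introduction

The Willmore energy of a closed immersed surface is $W=\int|\vec H|^2dA$ in $\mathbb R^n$ and $W=\int(1+|\vec H|^2)\,dA$ in $S^n$. It is Möbius invariant, and a round sphere has $W=4\pi$. If $f$ is the stereographic projection of a surface $y$ in $S^n$ from a point $x$, then

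$$W(y)=4\pi\,\#y^{-1}(x)+\int|\vec H_f|^2\,dA \tag{1}$$

(see [LY] and [KL, §3]).

A *Willmore sphere* is a smooth immersion $y:S^2\to S^n$ that is critical for $W$. We parametrize it conformally by $\mathbb P^1=\mathbb C\cup\{\infty\}$. It is *full* if it lies in no round hypersphere.

### Previously known results

- Bryant [Br] for $n=3$ and Montiel [Mo] for $n=4$ proved that Willmore spheres have $W\in4\pi\mathbb Z$.
- For general $n$ the best known statement is $W\in2\pi\mathbb Z$. Ma, Wang and Wang [MWW, §1] derive it from work of Burstall, Dorfmeister–Wang and Burstall–Rawnsley. They conjecture that $W\in4\pi\mathbb Z$ for all $n>4$. (Their functional is our $W-4\pi$.)
- Willmore spheres were classified by twistor curves and adjoint transforms for $n=5$ in [MWW], and for all $n$ by Ma, Pedit and Wang [MPW]. These classification theorems do not give the energies.
- Kuwert and Schätzle proved that the Willmore flow of a sphere converges to a round sphere if $W\le8\pi$ and $n=3$ [KS2], and if $W<4\pi+\varepsilon(n)$ for any $n$ [KS1]. With Rivière's removability theorem [Ri], the argument of [KS2] extends to higher codimension, below the least energy of a non-round Willmore sphere and up to $8\pi$. The results above give the thresholds $8\pi$ for $n=4$ and $6\pi$ for $n\ge5$.

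### New results

**Theorem A.** *Let $y:\mathbb P^1\to S^n$ be a Willmore sphere.*

1. *The number $d=W(y)/4\pi$ is an integer.*
2. *There are real skew $4d\times4d$ matrices $\Theta_0,\Theta_1,\Theta_2$, a real $(n+2)\times4d$ matrix $\mathbf a$, and vectors $\mathbf b\in\mathbb R^{4d}$, $e\in\mathbb R^{n+2}$, such that*
$$\widehat Y(z)=\operatorname{Pf}\Theta(z)\,\big(e+\mathbf a\,\Theta(z)^{-1}\mathbf b\big),\qquad \Theta(z)=\Theta_0+(\operatorname{Re}z)\Theta_1+(\operatorname{Im}z)\Theta_2,$$
*is a polynomial in $z,\bar z$ and is a nonzero multiple of $(1,y(z))$ for every $z\in\mathbb C$.*
3. *As a map on the unit sphere $S^2\subset\mathbb R^3$, we have $y=P/Q$, where $P$ and $Q$ are polynomials of degree at most $d$ and $Q>0$ on $S^2$.*

**Theorem B.** *A full Willmore sphere in $S^n$ of energy $4\pi d$ satisfies $n\le2d$. If $n\ge2d-1$, it is Möbius equivalent to a minimal surface in $\mathbb R^n$ with $d$ planar ends:*
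$$f=\operatorname{Re}\sum_{i=1}^d\frac{v_i}{z-p_i},\qquad v_i\in\mathbb C^n\setminus\{0\}. \tag{2}$$

**Theorem C.** *Let $n\ge4$. A full Willmore sphere in $S^n$ of energy $4\pi d$ exists if and only if $d$ is an integer, $2d\ge n$, and $(n,d)\ne(5,3)$.*

*In any codimension, a Willmore sphere with $W\le8\pi$ is either round or Möbius equivalent to a complex hyperbola $z\mapsto v_1z+v_2/z$, where $v_1,v_2$ is a basis of $\mathbb C^2=\mathbb R^4$. The hyperbolas have $W=8\pi$.*

**Theorem D.** *Let $n\ge3$, and let $f_0:S^2\to\mathbb R^n$ be a smooth immersion with $W(f_0)\le8\pi$. Either $f_0$ is a Möbius image of a complex hyperbola, and so is stationary, or its Willmore flow exists for all time and converges smoothly to a round sphere.*

### Method

Anand [An] represents the holomorphic data of a harmonic sphere in $\mathrm U(N)$ by a monad, a complex of matrices linear in the coordinates whose size is the energy. Reality builds the monad from one half and its conjugate. The solution is then recovered by inverting one linear pencil.

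We carry this idea over to Willmore spheres. The symmetry group is now noncompact, so we construct the pencil directly. It turns out to be skew. Its size is therefore even, which gives the quantization, and its Pfaffians give the bounds on degree and codimension.

Section 2 uses Uhlenbeck's extended solutions [Uh] and Segal's Grassmannian model [Se], with one change: we enlarge the usual half-space of loops by a null plane tangent to the surface. The construction in Lemma 3 is Kalman's minimal realization from linear systems theory.

## 2. A holomorphic curve of isotropic subspaces

### The light cone model

We recall standard facts from [BPP, Ej], in the notation of [MWW, §§2–3]. Identify $S^n$ with the projectivized light cone in $\mathbb R^{n+1,1}$, and extend the Lorentz product $\langle\,,\rangle$ complex bilinearly. In a local coordinate $z$, let $Y$ be the lift of $y$ with $\langle Y_z,Y_{\bar z}\rangle=\frac12$. The bundles

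$$V=\operatorname{span}_{\mathbb C}(Y,Y_z,Y_{\bar z},Y_{z\bar z}),\qquad U=\operatorname{span}_{\mathbb C}(Y,Y_{\bar z})$$

are globally defined. The bundle $V$ is nondegenerate of rank four, $U$ is maximal isotropic in $V$, and $U\cap\bar U=\mathbb CY$. Since $\mathbb CY$ is trivial and $U/\mathbb CY\cong T^{0,1}\mathbb P^1$, we have $\deg U=-2$.

Write the trivial connection as $\mathrm d=D+A$, where $D$ preserves $V$ and $V^\perp$ and the skew one-form $A$ exchanges them. For sections $\xi$ of $V^\perp$, the structure equations include

$$Y_{zz}=-\tfrac s2Y+\kappa,\qquad \xi_z=D_z\xi+2\langle\xi,D_{\bar z}\kappa\rangle Y-2\langle\xi,\kappa\rangle Y_{\bar z}.$$

Here $\kappa\in V^\perp$ satisfies $2i\int\langle\kappa,\bar\kappa\rangle\,\mathrm dz\wedge\mathrm d\bar z=W-4\pi$. These equations give

$$D_{\bar z}U\subset U,\qquad A_zU=0,\qquad A_zV^\perp\subset U,\qquad \operatorname{tr}_{V^\perp}(A_{\bar z}A_z)=-2\langle\kappa,\bar\kappa\rangle. \tag{3}$$

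The surface is Willmore if and only if $V$ is harmonic. Equivalently,

$$\nabla^\lambda=D+\lambda^{-1}A_z\,\mathrm dz+\lambda A_{\bar z}\,\mathrm d\bar z$$

is flat for all $\lambda\in\mathbb C^*$. As $\mathbb P^1$ is simply connected, there is a unique $E_\lambda:\mathbb P^1\to \mathrm O(\mathbb C^{n+2},\langle\,,\rangle)$ with

$$\mathrm d(E_\lambda u)=E_\lambda\nabla^\lambda u,\qquad E_\lambda(\infty)=I.$$

It is holomorphic in $\lambda$. Let $\rho$ be $+1$ on $V$ and $-1$ on $V^\perp$. Uniqueness gives

$$E_1=I,\qquad \overline{E_\lambda}=E_{1/\bar\lambda},\qquad E_{-\lambda}=\rho(\infty)E_\lambda\,\rho. \tag{4}$$

The next lemma is a version of the finiteness of the uniton number [Uh, DW].

**Lemma 1.** *For some $m$, both $E_\lambda$ and $E_\lambda^{-1}$ are Laurent polynomials in $\lambda$ with exponents in $[-m,m]$.*

*Proof.* Consider

$$T_\lambda u=\big(\bar\partial u+(\lambda-1)A^{0,1}u,\ u(\infty)\big)$$

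as an operator from the Sobolev space $W^{1,4}(\mathbb P^1,\mathbb C^{n+2})$ to the sum of the space of $L^4$ $(0,1)$-forms and $\mathbb C^{n+2}$. The operator $T_1$ is invertible, because $H^0(\mathcal O)=\mathbb C$ and $H^1(\mathcal O)=0$. For $\lambda\ne0$, the gauge transformation $E_\lambda$ shows that $T_\lambda$ is invertible too.

The difference $T_\lambda-T_1$ is $\lambda-1$ times a compact operator. By the analytic Fredholm theorem, $T_\lambda^{-1}$ has at most a pole at $0$, of some order $m$. The same holds for $E_\lambda^{-1}v=T_\lambda^{-1}(0,v)$, and for $E_\lambda$, which is the adjoint of $E_\lambda^{-1}$. By (4) the same holds at $\lambda=\infty$. ∎

### The curve

On Laurent polynomials $u=\sum u_j\lambda^j$ with coefficients in $\mathbb C^{n+2}$, define a symmetric form, a conjugation and an evaluation by

$$B(u,v)=\sum_j\langle u_j,v_{-j}\rangle,\qquad \bar u(\lambda)=\overline{u(1/\bar\lambda)},\qquad \operatorname{ev}u=u(1).$$

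For $p\in\mathbb P^1$ put

$$\Lambda_p=\{u:u(-\lambda)=\rho(p)u(\lambda)\},\qquad \Lambda_p^+=U_p\oplus\lambda V_p^\perp\oplus\lambda^2V_p\oplus\lambda^3V_p^\perp\oplus\cdots.$$

The subspace $\Lambda_p^+$ is its own orthogonal space in $\Lambda_p$, and it meets its conjugate in $\mathbb CY(p)$. By (4), multiplication by $E(p)$ is an isometry of $\Lambda_p$ onto $\Lambda_\infty$ that commutes with conjugation.

Inside $\Lambda_\infty$, let $\mathcal T$ consist of the elements with all exponents $>m$, and let $\mathcal H$ consist of those with all exponents in $[-m,m]$. Then $\mathcal T^\perp=\mathcal H\oplus\mathcal T$. The space $\mathcal H$ is finite dimensional, nondegenerate and stable under conjugation. By Lemma 1, $\mathcal T\subset E(p)\Lambda_p^+\subset\mathcal T^\perp$. Hence

$$E(p)\Lambda_p^+=L_p\oplus\mathcal T,\qquad L_p:=\mathcal H\cap E(p)\Lambda_p^+,$$

and $L_p$ is its own orthogonal space in $\mathcal H$. Write $\dim\mathcal H=2h$, so that $\dim L_p=h$. The vector $X=EY\in\mathcal H$ is real, and

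$$L_p\cap\overline{L_p}=\mathbb C\,X(p),\qquad \operatorname{ev}X=Y. \tag{5}$$

**Proposition 2.**

1. *$L$ is a holomorphic subbundle of $\mathbb P^1\times\mathcal H$.*
2. *The skew form $\beta(\sigma,\tau)=B(\partial_z\sigma,\tau)$ on $L$ is holomorphic and has rank two everywhere. Its kernel never contains $X$.*
3. *$\deg L=-W/2\pi$.*

*Proof.* (1) The family $L$ is the image of the smooth bundle map $u\mapsto Eu \bmod\mathcal T$ on $U\oplus\lambda V^\perp\oplus\dots\oplus\lambda^{2m}V$. This map has constant rank, so $L$ is a smooth subbundle. A section of $L$ has the form $\sigma=Eu$ with $u\in\Lambda^+$. By (3),

$$\partial_{\bar z}\sigma=E(D_{\bar z}u+\lambda A_{\bar z}u)\in\mathcal H\cap E\Lambda^+=L.$$

(2) Since $L$ is isotropic and holomorphic, $\beta$ is tensorial, skew and holomorphic. For $\sigma=Eu$ and $\tau=Ev$, (3) gives

$$\beta(\sigma,\tau)=B(D_zu+\lambda^{-1}A_zu,\,v)=\langle D_zu_0,v_0\rangle.$$

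So $\beta$ is the pullback of a skew form on $U$ under the surjection $L\to U$, $\sigma\mapsto u_0$. That form is nondegenerate because $\langle Y_z,Y_{\bar z}\rangle=\frac12$. The surjection sends $X$ to $Y\neq0$.

(3) Let $L^0=\ker\beta$. Then $L/L^0\cong U$, so $\deg L=\deg L^0-2$.

Let $\pi_+$ be the projection onto positive powers of $\lambda$. On $\Lambda_\infty$, the projection $\Pi=E\pi_+E^{-1}$ has image $L^0\oplus\mathcal T$. It induces a projection of $\mathcal T^\perp/\mathcal T\cong\mathcal H$ onto $L^0$. By Chern–Weil theory,

$$\deg L^0=\frac i{2\pi}\int\operatorname{tr}(\Pi\,\mathrm d\Pi\wedge\mathrm d\Pi).$$

We have $\mathrm d\Pi=ERE^{-1}$, where $R=[E^{-1}\mathrm dE,\pi_+]$. Since $E^{-1}\mathrm dE=(\lambda^{-1}-1)A_z\mathrm dz+(\lambda-1)A_{\bar z}\mathrm d\bar z$,

$$Ru=A_zu_1\,\mathrm dz-\lambda A_{\bar z}u_0\,\mathrm d\bar z,\qquad \pi_+(R\wedge R)u=\lambda A_{\bar z}A_zu_1\,\mathrm dz\wedge\mathrm d\bar z.$$

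Thus $\Pi\,\mathrm d\Pi\wedge\mathrm d\Pi$ has finite rank. It kills $\mathcal T$ and takes values in $\mathcal T^\perp$, so its trace on $\mathcal T^\perp/\mathcal T$ equals its trace on $\Lambda_\infty$. This is the trace of $\pi_+R\wedge R$ on $\Lambda_p$, where $u_1$ ranges over $V_p^\perp$. By (3),

$$\deg L^0=-\frac i\pi\int\langle\kappa,\bar\kappa\rangle\,\mathrm dz\wedge\mathrm d\bar z=-\frac{W-4\pi}{2\pi}.\qquad∎$$

## 3. The monad and the proof of Theorem A

Let $e=(1,y(\infty))$. Choose a real null vector $e'\in V_\infty$ with $\langle e,e'\rangle=1$. Let $M$ be the sum of the line $U_\infty\cap e'^\perp$ and the part of $\mathcal H$ with positive exponents. Then $e$ and $e'$ are orthogonal to $M\oplus\bar M$, and

$$\mathcal H=L_\infty\oplus N,\qquad L_\infty=\mathbb Ce\oplus M,\qquad N:=\mathbb Ce'\oplus\bar M.$$

The subspace $N$ is isotropic, and $B$ identifies it with the dual of $L_\infty$.

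For all but finitely many $z$, the space $L_z$ is the graph of a map $\mathcal Z(z):L_\infty\to N$. This map is rational in $z$ and vanishes at $\infty$. Since $L_z$ is isotropic, the form $Z(z)(u,v)=B(\mathcal Z(z)u,v)$ is skew.

**Lemma 3.** *There are a complex symplectic space $(K,\omega)$ of dimension $-\deg L$ and linear maps $\alpha:K\to K$, $b:L_\infty\to K$, $a:K\to N$ such that*

$$\omega(\alpha\xi,\eta)=\omega(\xi,\alpha\eta),\qquad B(a\xi,v)=\omega(\xi,bv),\qquad \mathcal Z(z)=a(z-\alpha)^{-1}b.$$

*For every $z\in\mathbb C$, the map $(u,\xi)\mapsto u+a\xi$ is an isomorphism*

$$\{(u,\xi)\in L_\infty\oplus K:(z-\alpha)\xi=bu\}\longrightarrow L_z. \tag{6}$$

*Proof.* For polynomials $u,v\in L_\infty[z]$, let $\omega(u,v)$ be the coefficient of $z^{-1}$ in the expansion of $Z(z)(u(z),v(z))$ at $\infty$. This form is skew, and $\omega(zu,v)=\omega(u,zv)$.

Its radical $\mathcal R$ consists of those $u$ for which $\mathcal Zu$ is a polynomial. These are exactly the $L_\infty$-components of the polynomial sections of $L|_{\mathbb C}$.

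Write $L\cong\bigoplus\mathcal O(-k_i)$. Then $L|_{\mathbb C}$ has a polynomial frame $\sigma_1,\dots,\sigma_h$ such that the $z^{-k_i}\sigma_i$ form a frame at $\infty$. The $L_\infty$-components of the $\sigma_i$ generate $\mathcal R$ over $\mathbb C[z]$, and their determinant has degree exactly $\sum k_i$. Hence $K=L_\infty[z]/\mathcal R$ has dimension $\sum k_i=-\deg L$, and $\omega$ is nondegenerate on it.

Let $\alpha$ be multiplication by $z$, let $b$ send a constant to its class, and define $a$ by $B(a\xi,v)=\omega(\xi,bv)$. The coefficient of $z^{-j-1}$ in $Z(u,v)$ is $\omega(\alpha^jbu,bv)$. This proves the formula for $\mathcal Z$.

Fix $z\in\mathbb C$. Division with remainder gives $K=(z-\alpha)K+bL_\infty$, so the left side of (6) has dimension $h$. If $u+a\xi=0$ there, then $u=0$, $a\xi=0$ and $(z-\alpha)\xi=0$. So $\xi$ is $\omega$-orthogonal to both $bL_\infty$ and $(z-\alpha)K$, and $\xi=0$. The images in (6) therefore form a holomorphic subbundle of rank $h$ over $\mathbb C$. It agrees with $L$ for large $z$, hence everywhere. ∎

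**Proof of Theorem A(1).** By Proposition 2 and Lemma 3, $W/2\pi$ is the dimension of a symplectic space. So $W/2\pi=\dim K=2d$ for an integer $d$. ∎

**Proof of Theorem A(2).** By (5), the real vectors of $L_z$ form the line $\mathbb RX(z)$. We compute this line from (6).

Write $a\xi=\ell(\xi)e'+a_0\xi$ with $a_0\xi\in\bar M$. The vector $u+a\xi$ is real exactly when

$$\operatorname{Im}\ell(\xi)=0\quad\text{and}\quad u=ce+\overline{a_0\xi}\ \text{ for some }c\in\mathbb R.$$

For such $u$, the equation $(z-\alpha)\xi=bu$ says

$$\omega(\eta,(z-\alpha)\xi)-B(a_0\eta,\overline{a_0\xi})=c\,\ell(\eta)\qquad\text{for all }\eta\in K.$$

Both sides are complex linear in $\eta$, so it suffices to equate imaginary parts. Define

$$\Theta(z)(\eta,\xi)=\operatorname{Im}\big[\omega(\eta,(z-\alpha)\xi)-B(a_0\eta,\overline{a_0\xi})\big],\qquad \mathbf b=\operatorname{Im}\ell.$$

The first term in the bracket is skew and the second is Hermitian. So $\Theta(z)$ is a real skew form on $K\cong\mathbb R^{4d}$, affine in $\operatorname{Re}z$ and $\operatorname{Im}z$. Our conditions become

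$$\begin{pmatrix}\Theta(z)&-\mathbf b\\ \mathbf b^T&0\end{pmatrix}\begin{pmatrix}\xi\\ c\end{pmatrix}=0. \tag{7}$$

By (6), the map

$$(\xi,c)\mapsto ce+a_0\xi+\overline{a_0\xi}+(\operatorname{Re}\ell(\xi))\,e'$$

sends the solution space of (7) isomorphically onto $\mathbb RX(z)$. So the skew matrix in (7) has rank $4d$ for every $z$.

The kernel of such a matrix is spanned by the nonzero vector of its signed principal Pfaffians of size $4d$. This vector is polynomial in $z,\bar z$. Up to a fixed sign, it equals $\operatorname{Pf}\Theta\cdot(\Theta^{-1}\mathbf b,1)$ wherever $\Theta$ is invertible, in particular for large $z$. Put

$$\mathbf a\xi=\operatorname{ev}\big(a_0\xi+\overline{a_0\xi}+(\operatorname{Re}\ell(\xi))e'\big).$$

Since $\operatorname{ev}X=Y$, the polynomial $\widehat Y$ is everywhere a nonzero multiple of $Y$. ∎

**Proof of Theorem A(3).** On $K\otimes_{\mathbb R}\mathbb C=K\oplus\bar K$ we have

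$$\Theta(z)=\tfrac1{2i}(z\,\omega-\bar z\,\bar\omega)+\text{constant}.$$

So $z$ occurs in only one diagonal block of size $2d$, and $\bar z$ only in the other. Each Pfaffian above therefore has degree at most $d$ in $z$ and at most $d$ in $\bar z$. The monomial $z^d\bar z^d$ occurs only in $\operatorname{Pf}\Theta$, where its coefficient is nonzero. Hence $\widehat Y/(1+|z|^2)^d$ tends to a nonzero multiple of $e$ at $\infty$, and it is a nowhere vanishing lift of $y$ on $S^2$.

The quotients of $1,z,\bar z,|z|^2$ by $1+|z|^2$ are affine functions on $S^2\subset\mathbb R^3$. For $0\le i,j\le d$, the function $z^i\bar z^j/(1+|z|^2)^d$ is a product of $d$ of them. So this lift has the form $\pm(Q,P)$, with $P$ and $Q$ as claimed. ∎

## 4. Proof of Theorem B

**Lemma 4.** *For $u_1,\dots,u_{2k}\in L_\infty$, let $\phi(z)=\operatorname{Pf}\big(Z(z)(u_i,u_j)\big)$. If $\phi=O(z^{-d-1})$ at $\infty$, then $\phi\equiv0$.*

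*Proof.* Fix a basis of $K$. Let $\Omega(z)$ be the matrix of the skew form $\omega(\cdot,(z-\alpha)\cdot)$. Let $\Gamma$ be the matrix whose columns are the functionals $\omega(\cdot,bu_i)$. By Lemma 3, $\big(Z(u_i,u_j)\big)=-\Gamma^T\Omega^{-1}\Gamma$. The Schur complement formula gives

$$\phi\cdot\operatorname{Pf}\Omega=\pm\operatorname{Pf}\begin{pmatrix}\Omega&\Gamma\\-\Gamma^T&0\end{pmatrix}.$$

The right side is a polynomial. Since $\operatorname{Pf}\Omega$ has degree $d$, the left side tends to $0$ at $\infty$. So both sides vanish. ∎

We now work near $\infty$ in the coordinate $t=1/z$. For $u\in L_\infty$, the vector $\sigma_u=u+\mathcal Zu$ is a local holomorphic section of $L$. Because $N$ is isotropic, $\partial_tZ(u,v)=B(\partial_t\sigma_u,\sigma_v)$.

Trivialize the rank-two bundle $L/\ker\beta$ holomorphically near $t=0$ so that this form becomes the determinant. Let $\psi_u(t)\in\mathbb C^2$ be the image of $\sigma_u$. Then

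$$Z(u,v)=\int_0^t\det(\psi_u,\psi_v)\,\mathrm dt. \tag{8}$$

Put $C=\{u\in L_\infty:\psi_u\equiv0\}$ and $r=\dim L_\infty/C$.

**Step 1: $n+2\le2r$.** If $u\in C$, then $\mathcal Zu\equiv0$ by (8). So $C\subset L_p$ for all $p$. By (5), $C\cap\bar C$ lies in every line $\mathbb CX(p)$. It is therefore zero, since $y$ is not constant.

Every $X(p)$ is orthogonal to $C\oplus\bar C$. So the $X(p)$ span a space of dimension at most $2h-2(h-r)=2r$. Their evaluations $Y(p)$ span $\mathbb C^{n+2}$, because $y$ is full.

**Step 2: $r\le d+1$.** Let $G_j\subset\mathbb C^2$ be the space of $t^j$-coefficients of those $\psi_u$ that are $O(t^j)$. Then $G_0=\mathbb C^2$ and $r=\sum_j\dim G_j$. Let $\mu$ be the largest index with $G_\mu=\mathbb C^2$, and let $\nu\ge\mu$ be the largest with $G_\nu\ne0$. Then $r\le\mu+\nu+2$.

Choose $\epsilon_1,\epsilon_2\in\mathbb C^2$ with $\det(\epsilon_1,\epsilon_2)=1$ and $\epsilon_2\in G_\nu$. Choose $u_0,v_0,u_1,v_1\in L_\infty$ with leading terms

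$$\psi_{u_0}\sim\epsilon_1,\qquad\psi_{v_0}\sim\epsilon_2,\qquad\psi_{u_1}\sim t^\mu\epsilon_1,\qquad\psi_{v_1}\sim t^\nu\epsilon_2.$$

By (8), $Z(u_1,v_1)$ vanishes to order exactly $\mu+\nu+1$. Lemma 4 gives

$$r-1\le\mu+\nu+1\le d. \tag{9}$$

Together with Step 1, this proves $n\le2d$.

From now on assume $n\ge2d-1$. Then Step 1 forces $r=d+1$, so $\mu+\nu+1=d$ by (9).

**Step 3: $Z$ vanishes on a fixed hyperplane.** By (8),

$$\begin{aligned}&Z(u_0,v_0)Z(u_1,v_1)-Z(u_0,u_1)Z(v_0,v_1)+Z(u_0,v_1)Z(v_0,u_1)\\&\qquad=\Big(\frac1{\mu+\nu+1}-\frac1{(\mu+1)(\nu+1)}\Big)t^{d+1}+O(t^{d+2}).\end{aligned}$$

The left side is a Pfaffian, so it vanishes identically by Lemma 4. Hence $\mu\nu=0$, which gives $\mu=0$ and $\nu=d-1$.

Let $J=\{u\in L_\infty:\psi_u(0)\in\mathbb C\epsilon_2\}$, a hyperplane. For $u\in J$, (8) gives $Z(u,v_1)=O(t^{d+1})$, so $Z(u,v_1)\equiv0$. Thus every $\psi_u$ with $u\in J$ is parallel to $\psi_{v_1}$ for small $t\neq0$. By (8) again, $Z(u,u')\equiv0$ for all $u,u'\in J$.

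**Step 4: a point of multiplicity $d$.** The subspace $L'=J\oplus(N\cap J^\perp)$ is maximal isotropic, and $L'\cap L_\infty=J$. By Step 3 it contains $\sigma_u(t)$ for all $u\in J$. So $\dim(L_p\cap L')\ge h-1$ for $p$ near $\infty$, and then for all $p$ by analyticity.

Recall that the maximal isotropic subspaces of $\mathcal H$ form two connected families. Two of them belong to the same family exactly when their intersection has dimension congruent to $h$ modulo $2$. So $L'$ lies in the family opposite to all the $L_p$, and $\dim(L_p\cap L')=h-1$ for all $p$. Likewise $\overline{L'}$ is opposite to $\overline{L_p}$. Hence

$$\dim(L'\cap\overline{L'})\equiv\dim(L_p\cap\overline{L_p})=1\pmod2.$$

In particular $L'$ contains a real vector $q\ne0$.

The line bundle $\mathcal Q=L/(L\cap L')$ is dual under $B$ to $L'/(L\cap L')$. Since $L'$ is constant, $\deg\mathcal Q=\deg(L\cap L')$. These two degrees add up to $\deg L=-2d$, so $\deg\mathcal Q^*=d$.

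The functional $B(\cdot,q)$ is a holomorphic section of $\mathcal Q^*$. It vanishes at $p$ exactly when $q\in L_p$, that is, when $q\in\mathbb RX(p)$. At such a point, Proposition 2(2) provides a local holomorphic section $\sigma$ of $L$ with

$$\partial_zB(\sigma,q)\big|_p=\beta(\sigma(p),q)\ne0.$$

So all zeros are simple, and there are exactly $d$ of them, say $p_1,\dots,p_d$. At each of them, $Y(p_i)$ is proportional to $\operatorname{ev}q$. Hence $y(p_1)=\dots=y(p_d)$.

**Step 5: conclusion.** Let $f$ be the stereographic projection of $y$ from this point. By (1), the point has no further preimages and $f$ is minimal, hence harmonic. Change the coordinate so that no $p_i$ is $\infty$.

Near $p_i$, the map $f$ is the inversion of a smooth conformal immersion that vanishes at $p_i$. So $f=\operatorname{Re}\big(v_i/(z-p_i)\big)+O(1)$ with $v_i\ne0$. Subtracting these terms leaves a bounded harmonic function, which is constant. This gives (2) after a translation. ∎

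## 5. Proof of Theorem C

**Restrictions.** Suppose that $f$ has the form (2) with $d\le3$. Conformality says

$$\sum_{i,j}\frac{v_i\cdot v_j}{(z-p_i)^2(z-p_j)^2}=0.$$

The fourth-order poles give $v_i\cdot v_i=0$. For $d=2$ it follows that $v_1\cdot v_2=0$. For $d=3$ we obtain

$$(v_1\cdot v_2)(z-p_3)^2+(v_1\cdot v_3)(z-p_2)^2+(v_2\cdot v_3)(z-p_1)^2=0.$$

The three squares are linearly independent, so again all the products vanish.

Thus the $v_i$ span an isotropic subspace $I\subset\mathbb C^n$. The map $\operatorname{Re}:I\to\mathbb R^n$ is a homothety onto its image, and $f$ is a complex curve in that image. If $f$ is full, then $n=2\dim_{\mathbb C}I$ is even. By Theorem B, this excludes $(n,d)=(3,2)$ and $(n,d)=(5,3)$. The other restrictions are Theorems A and B.

Every Willmore sphere is a full Willmore sphere in the smallest round sphere containing it. If $d=1$, that sphere has dimension $2$, so the surface is round. If $d=2$, it has dimension $4$, and the surface is $v_1/(z-p_1)+v_2/(z-p_2)$ with $v_1,v_2$ a basis of $\mathbb C^2$. Moving $p_1,p_2$ to $\infty,0$ gives a hyperbola.

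**Examples.** Let $f=\operatorname{Re}F$ be a conformal immersion of $\mathbb P^1\setminus\{p_1,\dots,p_d\}$ in $\mathbb R^n$, where $F$ is rational with a simple pole at each $p_i$. In a coordinate $\zeta$ centred at a pole, $F=v/\zeta+O(1)$ with $v\cdot v=0$. Consequently

$$|\zeta|^2f=\operatorname{Re}(v\bar\zeta)+O(|\zeta|^2)\qquad\text{and}\qquad|\zeta|^2|f|^2=\tfrac12|v|^2+O(|\zeta|)$$

are both smooth, and $f/|f|^2$ is a smooth immersion at $\zeta=0$. So the minimal surface $f$ closes up to a Willmore sphere, of energy $4\pi d$ by (1). This sphere passes through $\infty$, so it is full exactly when $f$ lies in no affine hyperplane.

Let $\mathcal F\cong\mathbb C^d$ be the span of the functions $1/(z-p_i)$.

*Even $n=2k$, with $2\le k\le d$.* Take a generic $f=(g_1,\dots,g_k)\in\mathcal F^k$, viewed as a map to $\mathbb C^k$. The $g_j$ are independent and have poles at all the $p_i$. At each point $p$ of the domain, the condition $\mathrm df(p)=0$ has complex codimension $k\ge2$ in $\mathcal F^k$. So a generic $f$ is a full immersion.

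*Odd $n=2k+1$, with $k\ge2$ and $d\ge\max(4,k+1)$.* Bryant [Br] constructed a non-planar minimal immersion $\operatorname{Re}F_0:\mathbb P^1\setminus\{p_1,\dots,p_4\}\to\mathbb R^3$, where $F_0$ is rational with four simple poles. Normalize it so that $F_0(\infty)=0$, and choose further points $p_5,\dots,p_d$. The components of $F_0$ span a real three-dimensional subspace $\mathcal F_0\subset\mathcal F$.

Choose $g_1,\dots,g_{k-1}\in\mathcal F$ successively, so that $g_1$ has all $d$ poles and

$$\mathbb Cg_j\cap(\mathcal F_0+\mathbb Cg_1+\dots+\mathbb Cg_{j-1})=0.$$

This is possible because the vectors $g_j$ violating the last condition form a set of real dimension at most $2j+2<2d$. Then $f=(\operatorname{Re}F_0,g_1,\dots,g_{k-1})$ is a conformal immersion in $\mathbb R^3\times\mathbb C^{k-1}$ with $d$ ends. Its coordinates are the real parts of $2k+1$ elements of $\mathcal F$ that are independent over $\mathbb R$. So it is full.

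These two families cover all the pairs $(n,d)$ in the theorem. ∎

## 6. Proof of Theorem D

We follow the argument of Kuwert and Schätzle [KS2, §5], with Theorem C in place of Bryant's theorem. We use four known results, each valid in $\mathbb R^n$ for all $n$. Here $\mathrm{II}$ is the second fundamental form.

**(a) Small energy** [KS1]. There is $\varepsilon(n)>0$ such that the flow of a sphere with $W<4\pi+\varepsilon(n)$ exists for all time and converges smoothly to a round sphere.

**(b) Rescaled limits** ([KS1, §4], [KS2, §5]; see also [CFS]). Let $f_t$, $0\le t<T\le\infty$, be a maximal Willmore flow of a closed surface. There are $t_j\to T$, $r_j>0$ and $x_j\in\mathbb R^n$ such that, after reparametrization, $f_j=(f_{t_j}-x_j)/r_j$ converges smoothly on compact subsets of $\mathbb R^n$ to a proper Willmore immersion $\hat f:\hat\Sigma\to\mathbb R^n$ with $0<\int|\mathrm{II}|^2<\infty$.

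**(c) Ends** ([Hu], [KL, §3]). A complete connected oriented surface with integrable Gauss curvature is conformally a closed surface with finitely many punctures. A conformal immersion $g$ of such a punctured surface with finite area and finite $\int|\mathrm{II}|^2$ extends continuously as a branched immersion. Its multiplicities $\theta(p)\ge1$ satisfy $4\pi\sum_{g(p)=x}\theta(p)\le W(g)$ for every $x$.

**(d) Removability** ([Ri], [BR, Theorem I.2]). The Willmore equation says that a certain $\mathbb R^n$-valued one-form is closed. Suppose that $g$ in (c) is Willmore, that a puncture has multiplicity one, and that the period of this form around it vanishes. Then $g$ extends across the puncture as a smooth Willmore immersion.

Suppose first that $W(f_0)=8\pi$. If $f_0$ is Willmore, it is a Möbius image of a hyperbola by Theorem C. Otherwise the energy drops immediately. So we may assume $W(f_0)<8\pi$.

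Take a limit as in (b), and a component $\Sigma'$ of $\hat\Sigma$ on which $\mathrm{II}\not\equiv0$. Every compact subdomain of $\Sigma'$ embeds in $S^2$.

Suppose that $\Sigma'$ is not compact. Translate so that $0$ lies outside the closed set $\hat f(\hat\Sigma)$. For large $j$ the surfaces $f_j$ miss a fixed ball $B_\delta(0)$. Their inversions $g_j=f_j/|f_j|^2$ satisfy $|g_j|\le1/\delta$, and

$$W(g_j)\le W(f_0),\qquad\int|\mathrm{II}_{g_j}|^2=4W(g_j)-8\pi,\qquad\operatorname{Area}(g_j)\le\delta^{-2}W(g_j).$$

The last bound follows from $\operatorname{Area}(g_j)=-\int\vec H\cdot g_j$ and the Cauchy–Schwarz inequality. So $g=\hat f/|\hat f|^2$ is a Willmore immersion of $\Sigma'$ with finite area, finite $\int|\mathrm{II}|^2$ and $W(g)<8\pi$.

The metric induced by $\hat f$ is complete. By (c), $\Sigma'$ is a sphere with finitely many punctures. Since $\hat f$ is proper, $g$ tends to $0$ at each of them. As $W(g)<8\pi$, there is exactly one puncture, and it has multiplicity one. Then $\Sigma'\cong\mathbb C$ is simply connected, so the period in (d) vanishes.

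Hence $g$ extends to a Willmore sphere through $0$ with $W<8\pi$. By Theorem C it is round. So $\hat f(\Sigma')$ is a plane, contrary to the choice of $\Sigma'$.

Therefore $\Sigma'$ is compact. The reparametrizations then map $\Sigma'$ diffeomorphically onto $S^2$, and $W(f_{t_j})\to W(\hat f|_{\Sigma'})<8\pi$. By Theorem A this limit is $4\pi$. So (a) applies from some time $t_j$ on. ∎
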